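\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Aut}{{\mathrm {Aut}}}
\newcommand{\Out}{{\mathrm {Out}}}
\newcommand{\Irr}{{\mathrm {Irr}}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\bC}{{\mathbf{C}}}
\newcommand{\bF}{{\mathbf{F}}}
\newcommand{\bO}{{\mathbf{O}}}
\newcommand{\Al}{\textup{\textsf{A}}}
\newcommand{\Sy}{\textup{\textsf{S}}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}

\begin{document}

\title[Polynomial lower bounds for class numbers]
{On polynomial lower bounds\\ for the class number of a finite group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finite group $G$ has at least
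$|G:\Phi(G)|^{c\theta}$ conjugacy classes, where $c>0$ is an absolute
constant and $\theta$ is the least value of $\log k(S)/\log|S|$ over
the composition factors $S$ of $G$. This extends Keller's theorem on
solvable groups to all finite groups, with the best possible exponent
up to the value of $c$. It follows that a group with abelian Sylow
subgroups has at least $|G|^{\gamma}$ classes for an absolute
$\gamma>0$. It also follows that a group of order $n$ with trivial
Frattini subgroup has at least $\exp(c\sqrt{\log n/\log\log n})$
classes, which is sharp up to the constant and improves the bounds of
Pyber, Keller and Baumeister--Mar\'oti--Tong-Viet. The proof uses
Keller's theorem, Mar\'oti's bounds on the orders of permutation
groups, and the classification of finite simple groups.
\end{abstract}

\maketitle

\section{Introduction}

How few conjugacy classes can a finite group $G$ of given order have?
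Brauer's Problem~3 \cite{Brauer} asks for good lower bounds on the
class number $k(G)$ in terms of $|G|$, and the first bound of nearly
logarithmic size was found by Pyber \cite{Pyber}. No bound of the form
$k(G)\geq |G|^{\gamma}$, with fixed $\gamma>0$, holds for all groups.
Two obstructions are known. Kov\'acs and Leedham-Green \cite{KLG}
constructed groups of order $p^p$ with fewer than $p^3$ classes, and
simple groups of large degree or rank also have too few classes.

The first obstruction disappears modulo the Frattini subgroup
$\Phi(G)$. Improving a result of Pyber, Keller \cite{Keller} showed
that $k(G)\geq |G:\Phi(G)|^\beta$ for all solvable $G$ and an absolute
$\beta>0$. At the other extreme, when $G$ has trivial solvable radical,
Pyber obtained $\log|G|=O((\log k(G))^7)$, and Baumeister, Mar\'oti and
Tong-Viet \cite{BMT} lowered the exponent to $3+\varepsilon$. The
symmetric groups show that it cannot be lowered to $2$. These results
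leave open the right form of Keller's bound for non-solvable groups,
and the true growth of $k(G)$ when $\Phi(G)=1$.

We answer both questions up to absolute constants. For a finite group
$X\neq 1$ put
\[
e(X):=\frac{\log k(X)}{\log |X|},
\]
and let $\theta(X)$ be the least value of $e(S)$ over the composition
factors $S$ of $X$. Set $e(1)=\theta(1)=1$. Thus $\theta(X)=1$ exactly
when $X$ is solvable.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that every finite group $G$
satisfies
\[
k(G)\geq |G:\Phi(G)|^{c\,\theta(G)}.
\]
\end{theorem}

Every simple group shows that the exponent is optimal apart from the
value of $c$. In concrete terms, if the composition factors of $G$ of
Lie type have rank at most $r$ and the alternating ones have degree at
most $m$, where $m\geq5$, then the exponent is at least a constant
multiple of $1/(r+\sqrt m\log m)$. The point is that losses coming from
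different composition factors do not accumulate. For example, the
contribution of $S$ to the class number of $S\wr\Sy_m$ is very far from
$k(S)^m$ when $m$ is large, and yet only the worse of $S$ and $\Al_m$
enters the bound.

\begin{theorem}\label{thm:frattini}
There is an absolute constant $c>0$ such that, whenever $G$ is a finite
group and $n:=|G:\Phi(G)|\geq 3$,
\[
\log k(G)\geq c\sqrt{\frac{\log n}{\log\log n}}.
\]
The symmetric groups attain this bound up to the value of $c$.
\end{theorem}

Our third result says that the two obstructions above are the only
ones. Here $\bF(G)$ is the Fitting subgroup.

\begin{theorem}\label{thm:reduction}
There is an absolute constant $c>0$ such that
\[
e(G)\geq c\,\theta(G)\,e(\bF(G))
\]
for every finite group $G$. In particular, let $\mathcal C$ be a class
of finite groups closed under normal subgroups and quotients. Then $e$
is bounded away from $0$ on $\mathcal C$ if and only if it is bounded
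away from $0$ on the simple groups and the groups of prime power order
in $\mathcal C$.
\end{theorem}

\begin{corollary}\label{cor:sylow}
There is an absolute constant $c>0$ with the following property. If all
Sylow subgroups of $G$ have derived length at most $\delta$, then
$k(G)\geq |G|^{c/4^{\delta}}$. In particular, there is $\gamma>0$ such
that $k(G)\geq|G|^\gamma$ for all finite groups $G$ with abelian Sylow
subgroups.
\end{corollary}

As far as we recall, the last assertion was conjectured by Pyber; we
have not been able to check the source. For solvable groups it is a
direct consequence of Keller's theorem, and in general it needs only a
crude form of Theorem~\ref{thm:main}. We show that any admissible
$\gamma$ is smaller than $1/5$. We do not compute our constants, and we
do not claim that the factor $4^\delta$ is optimal. Nor do we address
Brauer's Problem~3 for arbitrary groups, where the Frattini subgroup is
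the main difficulty; see \cite{Jaikin} for nilpotent groups.

As in \cite{Pyber} and \cite{BMT}, we produce conjugacy classes by
colouring the simple factors of a normal section with their
automorphism orbits. This is efficient when the factors have many
automorphism orbits. It loses too much when small factors are permuted
by a large alternating group. In that case we count elements outside
the section, using the labelled cycle types familiar from wreath
products \cite[Section~4.2]{JK}. The extension at hand need not be a
wreath product, but cycles of suitable prime lengths behave as if it
were.

Section~\ref{sec:prelim} collects the results that we quote, and
Section~\ref{sec:perm} contains two lemmas on permutation groups. For
groups with trivial solvable radical, the large composition factors are
dealt with in Section~\ref{sec:large} and the small ones in
Section~\ref{sec:small}. The results stated above are deduced in
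Section~\ref{sec:proofs}.

\section{Some preliminary facts}\label{sec:prelim}

All groups are finite and logarithms are natural. We write $A\ll B$, or
$B\gg A$, if $A\leq CB$ for an absolute constant $C$, and $A\asymp B$
if both $A\ll B$ and $B\ll A$. It is convenient to put
$\rho(G):=1/\theta(G)\geq1$.

\subsection{Class numbers}
For a normal subgroup $N$ of $G$ we have
\begin{equation}\label{eq:gallagher}
k(G/N)\leq k(G)\quad\text{and}\quad k(N)\leq |G:N|\,k(G),
\end{equation}
since a $G$-class contained in $N$ is a union of at most $|G:N|$
classes of $N$.

\begin{theorem}[Keller \cite{Keller}]\label{thm:keller}
There is an absolute constant $\beta>0$ such that $k(X)\geq|X|^\beta$
for every solvable group $X$ with $\Phi(X)=1$.
\end{theorem}

\subsection{Orders of permutation groups}

\begin{theorem}[Mar\'oti \cite{Maroti}]\label{thm:maroti}
Let $K\leq \Sy_n$.
\begin{itemize}
\item[(i)] If $K$ is primitive and does not contain $\Al_n$, then
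$|K|<3^n$.
\item[(ii)] If $d\geq4$ and $K$ has no alternating composition factor
of degree greater than $d$, then
$|K|\leq (d!)^{(n-1)/(d-1)}\leq d^{\,n}$.
\end{itemize}
\end{theorem}

\subsection{Simple groups}
For a non-abelian simple group $S$, let $k^*(S)$ be the number of
$\Aut(S)$-orbits on $S$, and let $\mu(S)$ be the least index of a
proper subgroup. By Burnside's $p^aq^b$-theorem, $S$ has at least four
element orders. Hence $k^*(S)\geq4$.

\begin{lemma}\label{lem:simple}
Let $S$ be a non-abelian simple group.
\begin{itemize}
\item[(i)] $\log|\Out(S)|\ll\log k^*(S)$ and
$\log k(S)\asymp\log k^*(S)$.
\item[(ii)] If $S=\Al_m$, then $\log k^*(S)\asymp\sqrt m$ and
$\rho(S)\asymp\sqrt m\log m$.
\item[(iii)] If $S$ is of Lie type of rank $r$, then
$\rho(S)\ll r\ll\log k^*(S)$.
\item[(iv)] $\log|S|\ll(\log k^*(S))^3$.
\item[(v)] If $S$ is not alternating, then $\log|S|\ll(\log\mu(S))^2$.
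\end{itemize}
\end{lemma}

\begin{proof}
Finitely many groups can be absorbed into the constants. Also
$k^*(S)\leq k(S)\leq|\Out(S)|\,k^*(S)$, so the second half of (i)
follows from the first.

For $m\geq7$ we have $|\Out(\Al_m)|=2$, and $k^*(\Al_m)$ lies between
the number of partitions of $m$ into odd parts and the number of all
partitions of $m$. Both numbers have logarithm $\asymp\sqrt m$. This
gives (i), (ii) and (iv) for alternating groups.

Let $S$ be of Lie type over $\FF_q$, with $r$ the rank of the
underlying algebraic group and with the usual convention on $q$ for the
Suzuki and Ree groups. Then $\log|S|\ll r^2\log q$ and
$|\Out(S)|\ll r\log q$, by \cite{Atlas}. The corresponding group of
simply connected type has $q^r$ semisimple classes by a theorem of
Steinberg (see \cite[Theorem~3.1]{FG}), and its centre has order at
most $r+1$. Thus
\[
k^*(S)\geq \frac{q^r}{(r+1)|\Out(S)|}\geq q^{r/2}
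\]
for all but finitely many $S$. This gives (i), (iii) and (iv). Finally,
$\mu(S)$ exceeds the least degree of a nontrivial complex
representation of $S$, so $\log\mu(S)\gg r\log q$ by \cite{LS}. This
gives (v).
\end{proof}

\subsection{Colourings}\label{sec:colourings}
We call the $\Aut(S)$-orbits on $S$ the \emph{colours} of $S$. All
isomorphisms between two given simple groups induce the same bijection
on colours, so we identify the colours of isomorphic groups.

Let $Y/Z=\prod_{i\in\Omega}S_i$ be a product of non-abelian simple
groups, where $Y$ and $Z$ are normal in $G$. A \emph{colouring} of
$\Omega$ assigns a colour of $S_i$ to each $i$. Every element of $Y/Z$
determines a colouring, every colouring arises in this way, and $G$
acts on the colourings by permuting $\Omega$. Hence $k(G)$ is at least
the number of $G$-orbits on colourings. Taking constant colourings of a
chief factor, we obtain
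\begin{equation}\label{eq:kstar}
k^*(S)\leq k(G)
\end{equation}
for every non-abelian composition factor $S$ of $G$.

\section{Permutation groups}\label{sec:perm}

Let $K$ be transitive on a set $B$, and let
$\Delta_0\subset\Delta_1\subset\dots\subset\Delta_s=B$ be a maximal
chain of blocks, with $|\Delta_0|=1$. The stabilizer of $\Delta_j$
induces a primitive group $K_j$ on the translates of $\Delta_{j-1}$
inside $\Delta_j$. We call the $K_j$ the \emph{primitive components} of
the chain. Recall that $K$ embeds as a permutation group in
$K_1\wr\dots\wr K_s$.

The first lemma is a variant of a theorem of Babai and Pyber \cite{BP},
with a hypothesis on primitive components instead of composition
factors.

\begin{lemma}\label{lem:orbits}
Let $a\geq9$ and $b:=|B|$. Assume that each $K_j$ has degree at most
$a$ or does not contain the alternating group of its degree. Then
$|K|\leq a^b$, and the number $\gamma$ of $K$-orbits on the colourings
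of $B$ with four colours satisfies $\log\gamma\gg b/a^2$.
\end{lemma}

\begin{proof}
We may assume that $K=K_1\wr\dots\wr K_s$. Let $m_j$ be the degree of
$K_j$, and put $b_j:=m_1\cdots m_j$. Theorem~\ref{thm:maroti}(i) gives
$|K_j|\leq a^{m_j-1}$. By induction, any iterated wreath product of
some of the $K_j$, of degree $n$ say, has order at most $a^{n-1}$. This
proves the first claim.

Since $\gamma\geq4$, we may assume that $b>6a$. Let $j$ be minimal with
$b_j>6a$, and let $\gamma_j$ be the number of orbits of
$K_1\wr\dots\wr K_j$ on colourings with four colours. The number of
points of each colour is an invariant, so
$\gamma_j\geq\binom{b_j+3}{3}\geq a^2$. Now $\gamma$ is the number of
orbits of $K_{j+1}\wr\dots\wr K_s$ on the colourings of $b/b_j$ points
with $\gamma_j$ colours. Therefore
\[
\log\gamma\geq\frac{b}{b_j}(\log\gamma_j-\log a)
\geq\frac{b}{2b_j}\log\gamma_j .
\]
It remains to check that $\log\gamma_j\gg b_j/a^2$. If $m_j\leq a$,
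then $b_j\leq6a^2$ and this is clear. Otherwise
$\gamma_j\geq 4^{m_j}/|K_j|\geq(4/3)^{m_j}$, while $b_j\leq6am_j$.
\end{proof}

Given an integer $d$, call a simple group \emph{large} if it is
non-abelian and $k^*\geq d^2$, and \emph{small} otherwise. We always
write $\lambda:=\log d$.

\begin{lemma}\label{lem:products}
The following holds for all sufficiently large $d$. Let $K$ be a
transitive permutation group on a set $O$. Assume that $K$ is a direct
product of large simple groups, none of which is alternating of degree
greater than $d$. Then either $K$ is the alternating group on $O$, or
$|K|\leq2^{|O|}$.
\end{lemma}

\begin{proof}
We may assume that $K\neq1$. Every simple factor $T$ of $K$ satisfies
\begin{equation}\label{eq:mu}
\mu(T)\gg\lambda^2\quad\text{and}\quad \log|T|\ll\lambda\,\mu(T).
\end{equation}
Indeed, if $T=\Al_m$, then $\mu(T)=m$, and $2\lambda\ll\sqrt m$ by
Lemma~\ref{lem:simple}(ii), while $\log|T|\leq m\lambda$. Otherwise
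$2\lambda\leq\log|T|\ll(\log\mu(T))^2$ by Lemma~\ref{lem:simple}(v). In
particular $|O|\gg\lambda^2$.

Choose a minimal set of simple factors $T_1,\dots,T_s$ whose product
$D$ is transitive. The product of the other factors centralizes $D$,
so it is semiregular and $|K|\leq|D||O|$. It is therefore enough to
show that, unless $K$ is the alternating group on $O$, the ratio
$\log|D|/|O|$ tends to $0$ uniformly as $d\to\infty$.

Suppose that $s\geq2$. Let $a_j$ be the number of orbits of
$T_1\cdots T_{j-1}$ in one orbit of $T_1\cdots T_j$. By minimality
$a_j>1$. As $T_j$ permutes these $a_j$ orbits transitively,
$a_j\geq\mu(T_j)\gg\lambda^2$. Also $a_1\cdots a_s=|O|$. Hence
\[
a_1+\dots+a_s\leq a_1\cdots a_{s-1}+a_s\ll|O|/\lambda^2,
\]
and \eqref{eq:mu} gives $\log|D|\ll|O|/\lambda$.

Suppose that $s=1$. If $D$ is not alternating, then
$\log|D|\ll(\log|O|)^2$. Let $D=\Al_m$, where $m\gg\lambda^2$. By
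\cite[Theorem~5.2A]{DM}, either the action of $D$ is natural or
$|O|\geq\binom m2$. In the first case $D$ has trivial centralizer in
the symmetric group on $O$, so $K=D$. In the second case
$\log|D|\ll\sqrt{|O|}\log|O|$.
\end{proof}

\section{Large composition factors}\label{sec:large}

In this section and the next, $G\neq1$ has trivial solvable radical and
$\kappa:=\log k(G)$. Our goal is the following special case of
Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:radical}
We have $\log|G|\ll\rho(G)\,\kappa$.
\end{proposition}

Let $d$ be the least integer that is at least $d_0$ and at least the
degree of every alternating composition factor of $G$. Here $d_0$ is a
sufficiently large absolute constant. By Lemma~\ref{lem:simple}(ii),
\begin{equation}\label{eq:d}
\sqrt d\,\lambda\ll\rho(G).
\end{equation}
The implied constant in \eqref{eq:d} depends on $d_0$. We use
\eqref{eq:d} only in the last line of the proof of
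Proposition~\ref{prop:radical}, and no earlier implied constant depends
on $d_0$.

Let $U$ be the largest normal subgroup of $G$ all of whose composition
factors are small. Every minimal normal subgroup of $G/U$ is a product
of large simple groups. Write the socle of $G/U$ as
\[
N/U=T_1\times\dots\times T_t,
\]
with each $T_j$ simple and large. We allow $t=0$.

\begin{lemma}\label{lem:top}
We have
\[
\sum_{j=1}^t\log k^*(T_j)\leq2\kappa,\qquad \log k(N)\ll\kappa,
\qquad \log|G:U|\ll\rho(G)\,\kappa .
\]
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:maroti}(ii), $G$ induces a group of order at most
$d^t$ on $\{T_1,\dots,T_t\}$. Since $k^*(T_j)\geq d^2$, counting
colourings gives
\[
k(G)\geq d^{-t}\prod_j k^*(T_j)\geq\prod_j k^*(T_j)^{1/2}\geq d^t.
\]
This is the first claim. The socle $N/U$ has trivial centralizer in
$G/U$, so $|G:N|\leq d^t\prod_j|\Out(T_j)|$. By
Lemma~\ref{lem:simple}(i), $\log|G:N|\ll\kappa$, and the second claim
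follows from \eqref{eq:gallagher}. Finally,
$\log|T_j|\leq\rho(G)\log k(T_j)\ll\rho(G)\log k^*(T_j)$ for each $j$.
Summing over $j$ gives the third claim.
\end{proof}

\section{Small composition factors}\label{sec:small}

It remains to bound $|U|$. Let $L=\prod_{i\in\Omega}S_i$ be the socle
of $U$. The $S_i$ are small non-abelian simple groups, $L$ is normal in
$G$, and $\bC_U(L)=1$. We will prove that
\begin{equation}\label{eq:goal}
\log|L|\ll\sqrt{d\lambda}\;\kappa .
\end{equation}
By Lemma~\ref{lem:top}, we may do this by counting classes of $N$.

\subsection{Cells and their types}
A \emph{cell} is an orbit of $U$ on $\Omega$. For a cell $B$ put
\[
L_B:=\prod_{i\in B}S_i\quad\text{and}\quad \omega(B):=\log|L_B|,
\]
and let $N_B$ be the stabilizer of $B$ in $N$. A \emph{type} of $B$ is
an $N_B$-orbit on the colourings of $B$. Let $\gamma(B)\geq4$ be the
number of types.

All elements of $N$ that map $B$ to a given cell induce the same
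bijection on types, so we identify the types of cells in the same
$N$-orbit. Each element of $L$ assigns a type to every cell, and every
assignment occurs. The group $N$ acts on these assignments by permuting
the cells.

\begin{lemma}\label{lem:cells}
For every cell $B$,
\[
\omega(B)\ll\lambda^9\log\gamma(B)\quad\text{and}\quad
\omega(B)\ll\sqrt{\gamma(B)}.
\]
Moreover, $\log|U|\ll\log\lambda\cdot\log|L|$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:simple}(iv), a small non-abelian simple group $S$ has
$\log|S|\ll\lambda^3$. A simple section of $U$ is a section of a
composition factor of $U$. Hence there is $a\geq9$ with
$a\asymp\lambda^3$ such that $U$ has no section $\Al_m$ with $m>a$.

Let $b:=|B|$, and consider a maximal chain of blocks for $N_B$ on $B$.
As $U$ is transitive on $B$, the stabilizer in $U$ of a block
$\Delta_j$ is transitive on $\Delta_j$. It therefore induces a
nontrivial normal subgroup of the primitive component $K_j$. If $K_j$
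has degree $m\geq5$ and contains $\Al_m$, then so does this normal
subgroup, and thus $m\leq a$. So Lemma~\ref{lem:orbits} applies. It
gives $\log\gamma(B)\gg b/\lambda^6$, and the first claim follows
because $\omega(B)\ll b\lambda^3$.

The same lemma shows that $U$ induces a group of order at most
$a^{|\Omega|}$ on $\Omega$. Since $\bC_U(L)=1$, we get
\[
\log|U|\leq|\Omega|\log a+\sum_{i\in\Omega}\log|\Aut(S_i)|
\ll\log\lambda\cdot\log|L|.
\]

Finally, let $S$ be the isomorphism type of the factors in $B$, and put
$u:=k^*(S)$. The multiset of colours used is an invariant of a type.
For each $v\in\{3,\dots,u\}$ there are $\binom{b+1}{2}$ multisets of
size $b$ that use only the colours $1,2,v$ and contain $v$. Hence
$\gamma(B)\geq(u-2)\binom{b+1}2\geq ub^2/4$. As
$\log|S|\ll(\log u)^3\ll\sqrt u$, the second claim follows.
\end{proof}

\subsection{Orbits of cells}
Let $O$ be an orbit of $N$ on the set of cells. The group $K_O$ induced
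on $O$ is isomorphic to the product of those $T_j$ that act
nontrivially on $O$. We call $O$ \emph{natural} if $K_O\neq1$ and $K_O$
is the alternating group on $O$. In that case exactly one $T_j$ acts
nontrivially on $O$. If $O$ is not natural, then $|K_O|\leq2^{|O|}$ by
Lemma~\ref{lem:products}.

Let $\cO_j$ be the set of natural orbits on which $T_j$ acts
nontrivially, and let $J$ be the set of $j$ with
$\cO_j\neq\varnothing$. For $j\in J$ write $T_j=\Al_{m_j}$, so that
$\lambda^2\ll m_j\leq d$. Choose a cell $B_O$ in each natural orbit,
and put
\[
\omega_j:=\sum_{O\in\cO_j}\omega(B_O),\qquad
\gamma_j:=\prod_{O\in\cO_j}\gamma(B_O).
\]
The cells in the orbits of $\cO_j$ contribute $m_j\omega_j$ to
$\log|L|$. A sum of numbers that are all at least $2$ is at most their
product. So Lemma~\ref{lem:cells} gives
\begin{equation}\label{eq:omega}
\omega_j\ll\lambda^9\log\gamma_j\quad\text{and}\quad
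\omega_j\ll\sqrt{\gamma_j}.
\end{equation}
We split $J$ into three parts:
\begin{align*}
J_1&:=\{j\in J:\gamma_j\geq d^2\},\\
J_2&:=\{j\in J:\gamma_j<d^2,\ m_j\leq\sqrt d\},\\
J_3&:=\{j\in J:\gamma_j<d^2,\ m_j>\sqrt d\}.
\end{align*}
By \eqref{eq:omega}, we have $\omega_j\ll\lambda^{10}$ for
$j\in J_2\cup J_3$.

\begin{lemma}\label{lem:easy}
Let $\Sigma$ be the set of cells that lie in a non-natural orbit or in
an orbit of $\cO_j$ with $j\in J_1$. Then
\[
\sum_{B\in\Sigma}\omega(B)\ll\lambda^9\kappa\quad\text{and}\quad
\sum_{j\in J_2}m_j\omega_j\ll d^{1/4}\lambda^{10}\kappa .
\]
\end{lemma}

\begin{proof}
If $O$ is not natural, then
$|K_O|\leq2^{|O|}\leq\prod_{B\in O}\gamma(B)^{1/2}$. If $j\in J_1$,
then $N$ induces on the union of the orbits in $\cO_j$ a group of order
at most $d^{m_j}\leq\gamma_j^{m_j/2}$. So the group induced by $N$ on
$\Sigma$ has order at most $\prod_{B\in\Sigma}\gamma(B)^{1/2}$.
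Counting assignments of types to the cells in $\Sigma$, we obtain
\[
k(N)\geq\prod_{B\in\Sigma}\gamma(B)^{1/2}.
\]
The first claim now follows from Lemmas~\ref{lem:top} and
\ref{lem:cells}.

For $j\in J_2$, Lemma~\ref{lem:simple}(ii) gives
\[
m_j\omega_j\ll d^{1/4}\lambda^{10}\sqrt{m_j}
\ll d^{1/4}\lambda^{10}\log k^*(T_j).
\]
Summing over $j$ and using Lemma~\ref{lem:top} proves the second claim.
\end{proof}

\subsection{Labelled cycle types}
Colourings alone do not suffice for $J_3$. Here we use elements of $N$
that move the cells.

\begin{lemma}\label{lem:cycles}
We have $\sum_{j\in J_3}m_j\omega_j\ll\sqrt{d\lambda}\;\kappa$.
\end{lemma}

\begin{proof}
For $j\in J_3$, let $\pi_j:N\to T_j=\Al_{m_j}$ be the projection.
Identify every orbit in $\cO_j$ equivariantly with $\{1,\dots,m_j\}$.
For $1\leq\alpha\leq m_j$, let $M_{j,\alpha}$ be the product of the
groups $L_B$ over the cells $B$ in position $\alpha$, one from each
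orbit in $\cO_j$. Then $M_j:=\prod_\alpha M_{j,\alpha}$ is normal in
$N$, and $N$ permutes the $M_{j,\alpha}$ through $\pi_j$. Different
$M_j$ have no simple factor in common.

Put $E_j:=|\Aut(M_{j,\alpha})|$, which does not depend on $\alpha$. The
group $M_{j,\alpha}$ has order $\exp(\omega_j)$ and is generated by at
most $\omega_j/\log 2$ elements. Hence
\begin{equation}\label{eq:E}
\log E_j\ll\omega_j^2\ll\lambda^{20}.
\end{equation}

\smallskip
\noindent\textbf{(1) Separating the factors.}
Let $D_j$ be the centralizer in $N$ of all the $M_i$ with
$i\in J_3\setminus\{j\}$. We claim that $\pi_j(D_j)=T_j$.

Let $P$ be the subgroup of elements of $N$ that lie in $\ker\pi_i$ for
all these $i$. Then $\pi_j(P)=T_j$, the group $D_j$ is normal in $P$,
and $P$ normalizes each $M_{i,\alpha}$ with $i\neq j$. So $P/D_j$ is a
subdirect product of the groups $P/\bC_P(M_{i,\alpha})$. These have
orders at most $E_i$. Since $\log|T_j|\geq\sqrt d$ and $d\geq d_0$,
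\eqref{eq:E} shows that they are smaller than $T_j$. Thus $T_j$ is not
a composition factor of $P/D_j$. It follows that the normal subgroup
$\pi_j(D_j)$ of $T_j$ is nontrivial, which proves the claim.

\smallskip
\noindent\textbf{(2) A class invariant.}
The \emph{label} of $z\in M_{j,\alpha}$ is the tuple, indexed by
$\cO_j$, of the types of $z$ on the cells in position $\alpha$. There
are $\gamma_j$ labels, and all of them occur. Labels are preserved
under conjugation in $N$.

Let $g\in N$, and let $\alpha$ lie in a cycle of $\pi_j(g)$ of length
$\ell>1$. Then $g^\ell$ normalizes $M_{j,\alpha}$. If it induces an
inner automorphism, then that automorphism is conjugation by a unique
$z\in M_{j,\alpha}$, and we give the cycle the label of $z$. Otherwise
we leave the cycle unlabelled. Conjugating by $g$ shows that the
outcome does not depend on the choice of $\alpha$ in the cycle. For
each $j$, the multiset of pairs (length, label) over the labelled
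cycles of $\pi_j(g)$ depends only on the $N$-class of $g$.

\smallskip
\noindent\textbf{(3) Lengths and labels.}
Fix a set $\Lambda_j$ of
$h_j:=\min\{\gamma_j,\lceil\omega_j^2\rceil\}$ labels. By
\eqref{eq:omega}, we have $h_j\asymp\omega_j^2\ll\lambda^{20}$. Put
\[
X_j:=\varepsilon\sqrt{\frac{m_j\log m_j}{h_j}},
\]
where $\varepsilon>0$ is a small absolute constant. Let $\cP_j$ be the
set of odd primes $\ell\leq X_j$ that do not divide $E_j$.

Since $m_j>\sqrt d$, we have $m_j^{1/3}\leq X_j\leq m_j$ once $d_0$ is
large in terms of $\varepsilon$. By \eqref{eq:E}, only
$O(\lambda^{20})$ primes divide $E_j$. Chebyshev's estimates therefore
give $|\cP_j|\asymp X_j/\log m_j$, with constants independent of
$\varepsilon$. Consequently
$h_j\sum_{\ell\in\cP_j}\ell\ll\varepsilon^2m_j$. We fix $\varepsilon$
so that
\begin{equation}\label{eq:room}
h_j\sum_{\ell\in\cP_j}\ell\leq m_j .
\end{equation}
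Then
\begin{equation}\label{eq:count}
h_j|\cP_j|\gg\sqrt{\frac{h_jm_j}{\log m_j}}
\gg\frac{m_j\omega_j}{\sqrt{m_j\log m_j}}
\geq\frac{m_j\omega_j}{\sqrt{d\lambda}}.
\end{equation}

\smallskip
\noindent\textbf{(4) Realizing the invariants.}
For each $j\in J_3$ choose any subset
$Z_j\subseteq\cP_j\times\Lambda_j$. By \eqref{eq:room}, there is a
permutation $\sigma_j$ of $\{1,\dots,m_j\}$ with one cycle of length
$\ell$ for each $(\ell,\tau)\in Z_j$ and no other nontrivial cycle. It
is even, because the lengths are odd. By (1), there is $u_j\in D_j$
with $\pi_j(u_j)=\sigma_j$. Put $y_j:=u_j^{E_j}$.

The cycle lengths of $\sigma_j$ are prime to $E_j$, so $\pi_j(y_j)$ has
the same orbits as $\sigma_j$. If $\alpha$ lies in one of these, of
length $\ell$, then $u_j^\ell$ normalizes $M_{j,\alpha}$. Hence
$y_j^\ell=(u_j^\ell)^{E_j}$ centralizes $M_{j,\alpha}$. Let $y$ be the
product of the $y_j$, in any order. As $y_i$ centralizes $M_j$ for
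$i\neq j$, the element $y$ acts on $M_j$ as $y_j$ does.

Now define $x\in\prod_{j\in J_3}M_j$. In the cycle belonging to
$(\ell,\tau)\in Z_j$ pick one point $\alpha$, and let the component
$x_{j,\alpha}$ of $x$ in $M_{j,\alpha}$ have label $\tau$. Let all
remaining components of $x$ be trivial. Put $g:=xy$. Then
$\pi_j(g)=\pi_j(y_j)$, and
\[
g^\ell=x\cdot(yxy^{-1})\cdots(y^{\ell-1}xy^{1-\ell})\cdot y^\ell .
\]
For the chosen point $\alpha$, the product of the first $\ell$ factors
lies in $L$ and has component $x_{j,\alpha}$ in $M_{j,\alpha}$. So
$g^\ell$ acts on $M_{j,\alpha}$ as conjugation by $x_{j,\alpha}$. The
invariant of $g$ defined in (2) is therefore exactly
$(Z_j)_{j\in J_3}$.

Different choices of the $Z_j$ thus give different classes of $N$, and
\[
\log k(N)\geq\log2\cdot\sum_{j\in J_3}h_j|\cP_j| .
\]
The lemma follows from \eqref{eq:count} and Lemma~\ref{lem:top}.
\end{proof}

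\begin{proof}[Proof of Proposition~\ref{prop:radical}]
Every cell is accounted for in Lemma~\ref{lem:easy} or
Lemma~\ref{lem:cycles}. Since $d^{1/4}\lambda^{10}\ll\sqrt{d\lambda}$,
these lemmas prove \eqref{eq:goal}. By Lemma~\ref{lem:cells},
\[
\log|U|\ll\sqrt{d\lambda}\,(\log\lambda)\,\kappa
\ll\sqrt d\,\lambda\,\kappa .
\]
Now \eqref{eq:d} and Lemma~\ref{lem:top} give
$\log|G|\ll\rho(G)\,\kappa$.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

From now on $G$ is any nontrivial finite group, and
$\kappa:=\log k(G)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $R$ be the solvable radical of $G$. Applying
Proposition~\ref{prop:radical} to $G/R$ gives
$\log|G:R|\ll\rho(G)\kappa$. By Theorem~\ref{thm:keller} and
\eqref{eq:gallagher},
\[
\beta\log|R:\Phi(R)|\leq\log k(R)\leq\kappa+\log|G:R|\ll\rho(G)\kappa .
\]
As $R$ is normal in $G$, we have $\Phi(R)\leq\Phi(G)$. Hence
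$\log|G:\Phi(G)|\ll\rho(G)\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frattini}]
Let $S$ be a non-abelian composition factor of $G$. By
\eqref{eq:kstar} and Lemma~\ref{lem:simple}, we have
$\sqrt m\ll\kappa$ if $S=\Al_m$, and $\rho(S)\ll\kappa$ otherwise. Thus
$\rho(G)\ll\kappa\log(\kappa+2)$, and Theorem~\ref{thm:main} gives
\[
\log n\ll\kappa^2\log(\kappa+2).
\]
If $\kappa\geq\log n$, the required bound is clear. Otherwise
$\log(\kappa+2)\ll\log\log n$, and it follows from the display.
Finally, $\Phi(\Sy_m)=1$, $\log k(\Sy_m)\asymp\sqrt m$ and
$\log|\Sy_m|\asymp m\log m$. So the symmetric groups attain the bound
up to a constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Put $F:=\bF(G)$. Since $\Phi(G)\leq F$, Theorem~\ref{thm:main} gives
$\log|G:F|\ll\rho(G)\kappa$. By \eqref{eq:gallagher},
\[
e(F)\log|F|=\log k(F)\leq\kappa+\log|G:F|\ll\rho(G)\kappa .
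\]
As $e(F)\leq1$, we obtain $e(F)\log|G|\ll\rho(G)\kappa$, which is the
first assertion.

Suppose that $e\geq\eta>0$ on the simple groups and the groups of prime
power order in $\mathcal C$, and let $G\in\mathcal C$. The composition
factors of $G$ and the subgroups $\bO_p(G)$ lie in $\mathcal C$. So
$\theta(G)\geq\eta$ and $e(F)\geq\eta$, whence $e(G)\geq c\eta^2$. The
converse is trivial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sylow}]
A Sylow $2$-subgroup of $\Sy_m$ has derived length
$\lfloor\log_2m\rfloor$. So $G$ has no section $\Sy_m$ with
$m\geq2^{\delta+1}$. The group $\Al_m$ contains $\Sy_{m-2}$, and a
classical group of rank $r$ has $\Sy_{\lfloor r/2\rfloor}$ as a section
of its Weyl group. By Lemma~\ref{lem:simple}, it follows that
$\rho(G)\ll2^\delta$.

The group $F:=\bF(G)$ has derived length at most $\delta$. We recall
the argument for Bertram's bound \cite{Bertram}. Put
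$a_i:=\log|F:F^{(i)}|$. Applying \eqref{eq:gallagher} to the abelian
normal subgroup $F^{(i)}/F^{(i+1)}$ of $F/F^{(i+1)}$ gives
$a_{i+1}\leq2a_i+\log k(F)$. Hence $\log|F|\leq(2^\delta-1)\log k(F)$,
and so $e(F)\geq2^{-\delta}$. Now apply Theorem~\ref{thm:reduction}.
\end{proof}

We close by bounding from above the exponent $\gamma$ of
Corollary~\ref{cor:sylow}.

\begin{proposition}
There are arbitrarily large groups $G$ with abelian Sylow subgroups and
$k(G)<|G|^{1/5}$.
\end{proposition}

\begin{proof}
Let $V:=\FF_{2^{11}}$, and note that $2^{11}-1=23\cdot89$. Let
$H:=C_{89}\rtimes C_{11}$ act on $V$ by multiplications and field
automorphisms, and put $X:=V\rtimes H$. Then $|X|=2004992$ and
$k(H)=11+8=19$. The subgroup $C_{89}$ has $23$ orbits on the nontrivial
characters of $V$, all regular. The group $C_{11}$ fixes one of these
and permutes the others in two regular orbits. By Clifford theory,
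$k(X)=19+11+2=32$.

For a prime $r$ and a group $Y$ we have
\[
k(Y\wr C_r)=\frac{k(Y)^r-k(Y)}{r}+r\,k(Y).
\]
So $X_1:=X\wr C_3$ has $k(X_1)=11008$ and $|X_1|>2.41\cdot10^{19}$. For
$X_2:=X_1\wr C_5$ we get
\[
k(X_2)<3.24\cdot10^{19}<5^{1/5}|X_1|=|X_2|^{1/5}.
\]
Each of the primes $2,89,11,3,5$ occurs in a single abelian factor of
the obvious normal series of $X_2$. Hence the Sylow subgroups of $X_2$
are abelian, and the direct powers of $X_2$ are as required.
\end{proof}

\end{document}
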